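# A BV majorant for functions of bounded deformation: Lebesgue points, endpoint traces, and plasticity with damage

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $u\in BD(\mathbb R^n)$ satisfies $|u|\le V$ for a scalar function $V$ with $|DV|(\mathbb R^n)\le C|Eu|(\mathbb R^n)$. This gives the endpoint Meyers–Ziemer trace inequality for the symmetric gradient. It also settles the conjecture that $\mathcal H^{n-1}(S_u\setminus J_u)=0$ for every $u\in BD$.

We further prove Reshetnyak lower semicontinuity in $BD$ for integrands depending on a variable that converges only weakly in $W^{1,1}$. As a consequence, quasistatic evolutions exist for perfect plasticity coupled with damage in $W^{1,q}$, for all $q>1$ and all $n\geq2$. This includes $H^1$ damage in three dimensions.

## 1. Introduction

Throughout, $n\ge2$, $\mathbb M$ is the space of symmetric $n\times n$ matrices, and $Eu=\frac12(Du+Du^T)$. A point $x$ is a Lebesgue point of $u$ if the averages of $|u-\tilde u(x)|$ on $B_r(x)$ tend to zero for some vector $\tilde u(x)$. We write $S_u$ for the set of other points and $J_u\subset S_u$ for the approximate jump set. Both are Borel sets [AFP, §3.6]. For a nonnegative Radon measure $\mu$, put
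$$
Mu(x)=\sup_{r>0}\frac1{|B_r|}\int_{B_r(x)}|u|,\qquad \|\mu\|_*=\sup_{x,r}\frac{\mu(B_r(x))}{r^{n-1}} .
$$

### 1.1 Previously known results

Two basic tools of $BV$ theory, truncation and the coarea formula, are missing in $BD$. This has left three problems open.

**Plasticity with damage.** The dissipation in these models depends on a damage variable $\alpha\in W^{1,q}$ and on the plastic strain $p=Eu-e$. Its lower semicontinuity, and the existence of evolutions, were proved by Crismale [Cr] for $q>n$. Crismale and Orlando [CO1] treated $q=n$ for integrands of product form.

For $1<q<n$, they later proved lower semicontinuity for the integrand $V(\alpha)|p|$, assuming that the elastic strains $e$ converge *strongly* [CO2]. The existence proof provides only weak convergence [CO2, Remark 3.4]. Thus the case $q=2$, $n=3$, used in mechanics, remained open.

**The endpoint trace inequality.** Meyers and Ziemer [MZ] proved that $\int|u|\,d\mu\le C\|\mu\|_*\int|\nabla u|$. With $Eu$ in place of $\nabla u$, several consequences of this inequality are known:

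- traces on Lipschitz hypersurfaces [Te, Ba];
- the embedding into $L^{n/(n-1),1}$ [SV];
- trace inequalities for measures of growth $r^{n-s}$ with $s<1$, due to Gmeineder, Raiţă and Van Schaftingen [GRV].

The authors of [GRV] note that, for general measures, the endpoint $s=1$ was known only for full derivatives.

**Lebesgue points.** The Federer–Vol'pert theorem states that $\mathcal H^{n-1}(S_u\setminus J_u)=0$ for $u\in BV$. For $u\in BD$, Ambrosio, Coscia and Dal Maso [ACD] proved the weaker statement that $|Ev|(S_u\setminus J_u)=0$ for every $v\in BD$. Conti, Focardi and Iurlano [CFI] proved the full statement in the subspace $SBD^p$, $p>1$. De Philippis and Rindler state the general case as a conjecture and call it "one of the major open problems in the theory of BD-maps" [DR, Conjecture 1.3].

### 1.2 New results

We solve all three problems.

**Theorem A.** *There is $C=C(n)$ such that every $u\in BD(\mathbb R^n)$ has the following properties.*

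1. *There is $V\in L^{n/(n-1)}(\mathbb R^n)\cap BV_{\rm loc}(\mathbb R^n)$ with $|u|\le V$ a.e. and $|DV|(\mathbb R^n)\le C|Eu|(\mathbb R^n)$.*
2. *For every nonnegative Radon measure $\mu$ with $\|\mu\|_*<\infty$,*
$$\int Mu\,d\mu\le C\|\mu\|_*\,|Eu|(\mathbb R^n).\tag{1.1}$$

**Theorem B.** *If $\Omega\subset\mathbb R^n$ is open and $u\in BD_{\rm loc}(\Omega)$, then $\mathcal H^{n-1}(S_u\setminus J_u)=0$.*

**Theorem C.** *Let $\Omega$ be bounded and open. Let $\Phi:\Omega\times\mathbb R^m\times\mathbb M\to[0,\infty]$ be lower semicontinuous, and convex and positively $1$-homogeneous in its last variable. Set*
$$\mathcal D(\alpha,p)=\int_\Omega\Phi\Big(x,\tilde\alpha(x),\frac{dp}{d|p|}(x)\Big)\,d|p|(x).$$
*Suppose that*

- *$\alpha_k\rightharpoonup\alpha$ weakly in $W^{1,1}(\Omega;\mathbb R^m)$;*
- *$u_k\to u$ in $L^1(\Omega;\mathbb R^n)$ and $\sup_k|Eu_k|(\Omega)<\infty$;*
- *$e_k\rightharpoonup e$ weakly in $L^1(\Omega;\mathbb M)$.*

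*Then*
$$\mathcal D(\alpha,Eu-e)\le\liminf_{k\to\infty}\mathcal D(\alpha_k,Eu_k-e_k).$$

**Theorem D.** *For every $n\ge2$ and $q\in(1,\infty)$, the model of perfect plasticity with damage in $W^{1,q}$ described in Section 6 has an energetic solution starting from any stable initial state.*

In Theorem C, weak convergence in $W^{1,1}$ cannot be relaxed to weak\* convergence in $BV$. A counterexample on $(-1,1)^n$ is given by $\Phi(x,a,\xi)=|a||\xi|$, $\alpha_k=\min(1,k|x_1|)$, $e_k=0$ and $u_k=u=b\,1_{\{x_1>0\}}$ with $b\ne0$.

### 1.3 Method

The proofs start from the identity
$$\operatorname{div}\big(\nabla F(u)\big)=D^2F(u):Eu,\qquad u\in C^1,\ F\in C^2,\tag{1.2}$$
which holds because $D^2F$ is symmetric. Friedrich, Perugini and Solombrino [FPS] used it to study surface energies. We use it with compactly supported $F$, so that the right-hand side involves only the strain at points where $u$ lies in a prescribed ball.

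For Theorem A, this lets us charge the oscillations of $u$ at different scales to disjoint parts of its graph, which replaces the coarea formula. Two further ingredients are adapted from elsewhere: the proof of velocity averaging lemmas [GLPS, PS], and the John–Strömberg local oscillation, used on dyadic cubes as in [Le]. For Theorem C, whose proof is independent of Theorem A, the identity replaces truncation.

We use two standard facts.

**(F1)** If $u\in BD_{\rm loc}$, then $|Eu|$ vanishes on $\mathcal H^{n-1}$-null sets. It also vanishes on Borel sets of finite $\mathcal H^{n-1}$ measure that are disjoint from $J_u$. See [ACD] or [DR, Theorem 1.2].

**(F2)** If $\alpha\in W^{1,1}_{\rm loc}$, then $\mathcal H^{n-1}(S_\alpha)=0$ [AFP, §3.7].

In particular, the integrals in Theorem C are well defined. Below, $\rho_r$ is a standard even mollifier, $P$ denotes perimeter, and $\ell(Q)$ is the side of an axis-parallel cube $Q$.

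## 2. Rigidity from the strain on a range of values

**Lemma 2.1.** *Let $Q=(-\frac12,\frac12)^n$ and $u_k\in C^1(\overline Q;\mathbb R^n)$. Let $A_k$ be finite unions of cubes with $|A_k|\to0$. Assume that*
$$
\int_{(Q\setminus A_k)\cap\{|u_k|<k\}}|Eu_k|\,dx+P(A_k)\to0,\qquad |\{x\in Q:|u_k|\le1\}|\ge\tfrac12 .
$$
*Then a subsequence converges a.e. in $Q$ to a map $x\mapsto b+Wx$ with $W$ skew-symmetric.*

*Proof.* Put $\theta_k=1-1_{A_k}$. For $F\in C_c^\infty(B_k;\mathbb C)$, identity (1.2) gives
$$
\operatorname{div}\big(\theta_k\nabla F(u_k)\big)=\theta_kD^2F(u_k):Eu_k+\nabla F(u_k)\cdot D\theta_k\quad\text{in }Q .
$$
Hence, with $\varepsilon_k\to0$ independent of $F$,
$$
\big|\operatorname{div}(\theta_k\nabla F(u_k))\big|(Q)\le\varepsilon_k\big(\|D^2F\|_\infty+\|\nabla F\|_\infty\big).\tag{2.1}
$$
Fix $\chi\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{1/2}$. For $\xi\in\mathbb R^n$ and $L\ge1$, let $F_{\xi,L}(v)=\chi(v/L)e^{i\xi\cdot v}$. Then
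$$
|\nabla F_{\xi,L}-i\xi F_{\xi,L}|\le C/L,\qquad |D^2F_{\xi,L}|\le C(1+|\xi|)^2.\tag{2.2}
$$

*Step 1: a Fourier estimate.* Let $Y\in L^\infty(\mathbb R^n;\mathbb C^n)$ have compact support, and suppose that $\nu=\operatorname{div}Y$ is a finite measure. Write $\omega=z/|z|$. We claim that
$$
\int_{|z|>R}|\omega\cdot\widehat Y(z)|^2\,dz\le\frac CR\,\|Y\|_\infty\,|\nu|(\mathbb R^n).\tag{2.3}
$$
Let $\gamma$ be the Gaussian of mass one and width $1/R$. Then
$$\|\nu*\gamma\|_2^2\le\|\nu*\gamma\|_1\|\nu*\gamma\|_\infty\le CR\,|\nu|(\mathbb R^n)\|Y\|_\infty .$$
By Plancherel's theorem, the left side is at least $cR^2\int_{R<|z|\le2R}|\omega\cdot\widehat Y|^2$. Summing over dyadic shells proves (2.3).

*Step 2: compactness.* Fix $\varphi\in C_c^\infty(Q;[0,1])$ and $\psi\in C_c^\infty(\mathbb R^n)$. Constants in this step may depend on $\varphi$, $\psi$ and $\sup_k\varepsilon_k$. Write $\psi(v)=\int a(\xi)e^{i\xi\cdot v}d\xi$ with $a$ a Schwartz function, and set
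$$
g_k=\varphi\theta_k\psi(u_k),\qquad w_k^\xi=\varphi\theta_kF_{\xi,k}(u_k),\qquad Y_k^\xi=\varphi\theta_k\nabla F_{\xi,k}(u_k).
$$
For large $k$ we have $\operatorname{supp}\psi\subset B_{k/2}$, so $g_k=\int a(\xi)w_k^\xi\,d\xi$. By (2.1) and (2.2),
$$
\|w^\xi_k\|_2\le1,\quad\|Y_k^\xi-i\xi w_k^\xi\|_2\le \frac Ck,\quad\|Y_k^\xi\|_\infty\,|\operatorname{div}Y_k^\xi|(\mathbb R^n)\le C(1+|\xi|)^3 .
$$
Thus (2.3) yields
$$
\int_{|z|>R}|\omega\cdot\xi|^2\,|\widehat{w_k^\xi}(z)|^2dz\le C\Big(\frac{(1+|\xi|)^3}R+\frac1{k^2}\Big).
$$
For $\tau>0$, the Cauchy–Schwarz inequality gives
$$
|\widehat{g_k}(z)|^2\le\Big(\int\frac{|a(\xi)|\,d\xi}{\tau^2+|\omega\cdot\xi|^2}\Big)\int|a(\xi)|\big(\tau^2+|\omega\cdot\xi|^2\big)|\widehat{w_k^\xi}(z)|^2d\xi .
$$
The integrals of $|a|$ over affine hyperplanes are uniformly bounded, so the first factor is at most $C/\tau$. Integrating in $z$ and choosing $\tau=R^{-1/2}+k^{-1}$, we obtain
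$$
\int_{|z|>R}|\widehat{g_k}|^2dz\le C\big(R^{-1/2}+k^{-1}\big).
$$
The $g_k$ are uniformly bounded and supported in $Q$, so they are precompact in $L^2$. Since $|A_k|\to0$ and $\varphi$ is arbitrary, the sequence $\psi(u_k)$ is precompact in $L^2(Q)$.

Apply this to a countable family of functions $\psi$ that is dense in $C_0(\mathbb R^n)$. Along a diagonal subsequence, all the $\psi(u_k)$ converge a.e. The family separates the points of the compact space $\mathbb R^n\cup\{\infty\}$. Therefore $u_k$ converges a.e. to a measurable map $u:Q\to\mathbb R^n\cup\{\infty\}$. By the second hypothesis, the set $G=\{u\ne\infty\}$ has measure at least $\frac12$.

*Step 3: the limit.* By (2.1), $\operatorname{div}(1_G\nabla F(u))=0$ in $Q$ for every $F\in C_c^\infty(\mathbb R^n;\mathbb C)$. Take $F=F_{t\xi,L}$ with $t\ne0$ and let $L\to\infty$. This gives
$$\xi\cdot\nabla\big(1_Ge^{it\xi\cdot u}\big)=0\quad\text{in }Q.\tag{2.4}$$
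Letting $t\to0$ shows that $\xi\cdot\nabla1_G=0$ for all $\xi$. Hence $G=Q$ up to a null set.

Now use (2.4) for all rational $t\neq0$. For each $\xi$, it follows that $(u(x+\xi)-u(x))\cdot\xi=0$ for a.e. $x\in Q\cap(Q-\xi)$. By Fubini's theorem,
$$(u(x)-u(y))\cdot(x-y)=0\quad\text{for a.e. }(x,y)\in Q\times Q.\tag{2.5}$$
Choose affinely independent points $y_0,\dots,y_n$ for which (2.5) holds for a.e. $x$. Subtracting these equations gives
$$u(x)\cdot(y_0-y_j)=u(y_j)\cdot(x-y_j)-u(y_0)\cdot(x-y_0),\qquad j=1,\dots,n.$$
So $u$ is affine, and (2.5) shows that its linear part is skew-symmetric. ∎

Fix $\delta=16^{-n}$. For a bounded measurable map $u$ on a cube $Q$, define its *local oscillation* by
$$
h(Q)=\min\big\{h\ge0:\ |\{x\in Q:|u(x)-c|>h\}|\le\delta|Q|\text{ for some }c\in\mathbb R^n\big\}.
$$
The minimum exists: the centres $c$ of a minimizing sequence are bounded, and Fatou's lemma applies. The *children* of $Q$ are the $2^n$ cubes obtained by bisecting its sides.

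The next lemma says that the oscillation decays unless there is strain where $u$ is close to its typical value. Moreover, that strain cannot be confined to a family of cubes of small total surface area.

**Lemma 2.2.** *There are $K\ge10$ and $\varepsilon\in(0,1)$, depending only on $n$, with the following property. Let $Q$ be a cube, $u\in C^1(\overline Q;\mathbb R^n)$, $c\in\mathbb R^n$ and $H>0$. Suppose that*
$$|\{x\in Q:|u-c|>H\}|\le\delta|Q|,\qquad h(Q')>\tfrac34H\ \text{ for some child }Q'.$$
*Then, for every finite family of cubes $Q_i$ with union $A$,*
$$
\varepsilon H\ell(Q)^{n-1}\le\int_{(Q\setminus A)\cap\{|u-c|<KH\}}|Eu|\,dx+H\sum_i\ell(Q_i)^{n-1}.\tag{2.6}
$$

*Proof.* By translating and scaling both $x$ and $u$, we may take $Q=(-\frac12,\frac12)^n$, $c=0$ and $H=1$. Suppose that for every $k\geq 10$ the assertion fails with $K=k$ and $\varepsilon=1/k$, for some $u_k$ and $A_k$. Then $P(A_k)\le2n/k$ and $|A_k|\le1/k$. By Lemma 2.1, a subsequence of $u_k$ converges a.e. to an affine map $a(x)=b+Wx$.

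Fatou's lemma gives $|Q\cap\{|a|>1\}|\le\delta$. Since $2Wx=a(x)-a(-x)$,
$$|\{x\in Q:|Wx|>1\}|\le2\delta<8^{-n}.$$
Let $m=\max_{\overline Q}|Wx|$, attained at $x_0$. On the cube $\frac78x_0+\frac18Q\subset Q$, which has measure $8^{-n}$, we have $|Wx|\ge\frac34m$. Hence $m\le\frac43$.

On a child $Q'=x'+\frac12Q$ we therefore have $|a-a(x')|\le m/2\le\frac23$. It follows that
$$|Q'\cap\{|u_k-a(x')|>\tfrac34\}|\to0 .$$
For large $k$, the local oscillation of $u_k$ is thus at most $\frac34$ on every child. This is a contradiction. ∎

## 3. Proof of Theorem A

**Proposition 3.1.** *For $u\in C_c^1(\mathbb R^n;\mathbb R^n)$ there are a family $\mathcal S$ of half-open dyadic cubes and numbers $H_R>0$ such that, with $C=C(n)$,*
$$
|u|\le C\sum_{R\in\mathcal S}H_R1_R\ \text{ everywhere},\qquad\sum_{R\in\mathcal S}H_R\,\ell(R)^{n-1}\le C\int|Eu|\,dx .
$$

*Proof.* For each dyadic cube $Q$, choose a centre $c_Q$ attaining $h(Q)$. If $Q'$ is a child of $Q$, the exceptional sets of $Q$ and $Q'$ have total measure at most $(2^n+1)\delta|Q'|<|Q'|$. Some point of $Q'$ lies in neither, so
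$$|c_Q-c_{Q'}|\le h(Q)+h(Q').\tag{3.1}$$
All sufficiently large cubes have $h(Q)=0$ and $c_Q=0$. By continuity, $c_Q\to u(x)$ as $Q$ shrinks to $x$.

Call $Q$ *active* if $h(Q')>\frac34h(Q)$ for some child $Q'$. Active cubes meet $\operatorname{supp}u$ and have bounded side. Thus only finitely many have side at least $2^{-N}$, for each $N$. For active $Q$, put
$$
H_Q=\max\Big(h(Q),\max_{Q'\text{ child of }Q}h(Q')\Big)>0,\qquad I_Q=\big(|c_Q|-KH_Q,\ |c_Q|+KH_Q\big).
$$
Some child satisfies $h(Q')>\frac34H_Q$. So Lemma 2.2 applies to every active cube, with $c=c_Q$ and $H=H_Q$.

*Step 1: the boxes $Q\times I_Q$ cover the subgraph of $|u|$.* We claim that, for every $x$,
$$[0,|u(x)|)\subset\bigcup_{Q\ni x,\ Q\text{ active}}I_Q.\tag{3.2}$$
Let $Q_j$, $j\in\mathbb Z$, be the dyadic cube of side $2^{-j}$ containing $x$, and write $h_j=h(Q_j)$ and $c_j=c_{Q_j}$. If $Q_j$ is inactive with $h_j=0$ and $c_j=0$, then $h_{j+1}=0$ and $c_{j+1}=0$. So if no $Q_j$ is active, then $u(x)=0$ and (3.2) is trivial. Otherwise, the largest active $Q_j$ has $c_j=0$, and its interval contains $0$.

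Suppose that $Q_i$ is active, $j>i$, and $Q_l$ is inactive for $i<l<j$. Then $h_l\le(\frac34)^{l-i-1}H_{Q_i}$ for $i<l\le j$. By (3.1),
$$|c_j-c_i|\le h_i+2\sum_{l=i+1}^jh_l\le9H_{Q_i}.$$
Since $K\ge10$, this gives $|c_j|\in I_{Q_i}$. In particular, the intervals of consecutive active cubes intersect. The union in (3.2) is therefore an interval containing $0$ and every $|c_j|$. As $c_j\to u(x)$, (3.2) follows.

*Step 2: selection.* For active cubes, write $Q\prec R$ if $Q\subsetneq R$ and $I_Q\cap I_R\ne\emptyset$. Put $\eta=\varepsilon/2$. We define $\mathcal S$ by going through the active cubes in order of decreasing side. An active cube $Q$ is put in $\mathcal S$ if and only if
$$\sum_{R\in\mathcal S,\ Q\prec R}H_R\le\eta H_Q.\tag{3.3}$$
This condition involves only cubes larger than $Q$, so the definition is consistent.

*Step 3: the pointwise bound.* Fix $x$, and define a function on $\mathbb R$ by
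$$g=\sum_{R\in\mathcal S,\,R\ni x}1_{3I_R},$$
where $3I$ is the concentric interval of triple length. Let $Q\ni x$ be active. Then
$$\sum_{R\in\mathcal S,\ R\ni x,\ I_R\cap I_Q\ne\emptyset}|I_R|\ge\eta|I_Q|.$$
Indeed, if $Q\in\mathcal S$, the term $R=Q$ suffices. If $Q\notin\mathcal S$, the inequality follows from the failure of (3.3).

Whenever $I_R$ meets $I_Q$, we have $|3I_R\cap I_Q|\ge\min(|I_R|,|I_Q|)$. Consequently $\int_{I_Q}g\ge\eta|I_Q|$.

Let $0\le s<|u(x)|$. By (3.2), finitely many of these open intervals $I_Q$ cover $[0,s]$. In a minimal subcover, no point of $\mathbb R$ lies in more than two intervals. Summing over such a subcover gives
$$s\le\frac2\eta\int_{\mathbb R}g=\frac{12K}\eta\sum_{R\in\mathcal S,\ R\ni x}H_R .$$
This proves the first assertion.

*Step 4: the sum over the cubes.* Let $\mathcal S_N$ be the finite family of cubes in $\mathcal S$ with side at least $2^{-N}$. For $R\in\mathcal S_N$, put
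$$
A_R=\bigcup_{Q\in\mathcal S_N,\ Q\prec R}Q,\qquad Z_R=\{y\in R\setminus A_R:\ |u(y)|\in I_R\}.
$$
The sets $Z_R$ are pairwise disjoint. To see this, suppose that $y\in Z_Q\cap Z_R$ with $Q\ne R$. The two cubes are nested, say $Q\subsetneq R$, and $|u(y)|\in I_Q\cap I_R$. Hence $Q\prec R$ and $y\in A_R$, a contradiction.

Since $|u(y)-c_R|<KH_R$ implies $|u(y)|\in I_R$, inequality (2.6) gives
$$\varepsilon H_R\ell(R)^{n-1}\le\int_{Z_R}|Eu|\,dx+H_R\sum_{Q\in\mathcal S_N,\ Q\prec R}\ell(Q)^{n-1}.$$
Sum over $R$, exchange the order of summation, and use (3.3):
$$
\begin{aligned}
\varepsilon\sum_{R\in\mathcal S_N}H_R\ell(R)^{n-1}
&\le\int|Eu|\,dx+\sum_{Q\in\mathcal S_N}\ell(Q)^{n-1}\sum_{R\in\mathcal S,\ Q\prec R}H_R\\
&\le\int|Eu|\,dx+\frac\varepsilon2\sum_{Q\in\mathcal S_N}H_Q\ell(Q)^{n-1}.
\end{aligned}
$$
The last sum is finite and can be absorbed on the left. Letting $N\to\infty$ completes the proof. ∎

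**Proof of Theorem A.** First let $u\in C_c^1$, and take $V=C\sum_{R\in\mathcal S}H_R1_R$. Part 1 follows from $\|1_R\|_{n/(n-1)}=\ell(R)^{n-1}$ and $P(R)=2n\ell(R)^{n-1}$.

If $x_R$ is the centre of $R$, then $M1_R(x)\le C(1+|x-x_R|/\ell(R))^{-n}$. Therefore
$$\int M1_R\,d\mu\le C\sum_{j\ge0}2^{-jn}\mu\big(B_{2^j\ell(R)}(x_R)\big)\le C\|\mu\|_*\,\ell(R)^{n-1}.$$
Since $Mu\le C\sum_RH_R\,M1_R$, we obtain (1.1).

For general $u\in BD(\mathbb R^n)$, cutting off and mollifying gives $u_j\in C_c^\infty$ with $u_j\to u$ in $L^1$ and $\limsup_j\int|Eu_j|\le|Eu|(\mathbb R^n)$. By $BV$ compactness, a subsequence of the majorants $V_j$ converges in $L^1_{\rm loc}$, and its limit satisfies part 1. Also $Mu\le\liminf_jMu_j$ at every point, so (1.1) follows from Fatou's lemma. ∎

## 4. Proof of Theorem B

For $x\in\Omega$, define
$$\kappa(x)=\inf_{c\in\mathbb R^n}\ \limsup_{r\to0}\frac1{|B_r|}\int_{B_r(x)}|u-c|\,dy .$$
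This function is Borel, because $c$ and $r$ may be restricted to rational values. If $\kappa(x)=0$, any minimizing sequence of vectors $c$ is Cauchy, and its limit is a Lebesgue value of $u$ at $x$. Hence $S_u=\{\kappa>0\}$.

Suppose that $\mathcal H^{n-1}(S_u\setminus J_u)>0$. Then for some $t>0$ the Borel set $\{\kappa>t\}\setminus J_u$ has positive $\mathcal H^{n-1}$ measure. By the Besicovitch–Davies theorem, it contains a compact set $X$ with $0<\mathcal H^{n-1}(X)<\infty$. By Frostman's lemma, $X$ carries a probability measure $\mu$ with $\|\mu\|_*<\infty$. For both results see [Ma, Chapter 8]. By (F1), $|Eu|(X)=0$.

Let $\varphi\in C_c^\infty(\Omega;[0,1])$ equal $1$ near $X$. For small $r$, set $v_r=\varphi\,(u-u*\rho_r)\in BD(\mathbb R^n)$. Since $u*\rho_r\to u$ in $L^1_{\rm loc}$, the product rule gives
$$\limsup_{r\to0}|Ev_r|(\mathbb R^n)\le2\int\varphi\,d|Eu|.$$
For $x\in X$, choose $c=(u*\rho_r)(x)$ in the definition of $\kappa(x)$. As $u*\rho_r$ is continuous, we get $Mv_r(x)\ge\kappa(x)>t$. Now (1.1) yields
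$$t\le\limsup_{r\to0}\int Mv_r\,d\mu\le2C\|\mu\|_*\int\varphi\,d|Eu|.$$
Because $|Eu|(X)=0$, the last integral can be made arbitrarily small by the choice of $\varphi$. This contradicts $t>0$. ∎

**Corollary 4.1.**

1. *For $u\in BD(\mathbb R^n)$, the limit $u^*(x)$ of the averages of $u$ on $B_r(x)$ exists for $\mathcal H^{n-1}$-a.e. $x$. If $\|\mu\|_*<\infty$, then $\int|u^*|\,d\mu\le C\|\mu\|_*|Eu|(\mathbb R^n)$.*
2. *If $f$ is an $\mathbb R^n$-valued Radon measure with $\|\,|f|\,\|_*<\infty$, then $f=\operatorname{div}\sigma$ for a symmetric field $\sigma\in L^\infty(\mathbb R^n;\mathbb M)$ with $\|\sigma\|_\infty\le C\|\,|f|\,\|_*$.*

*Proof.* The limit exists at Lebesgue points and at jump points, hence $\mathcal H^{n-1}$-a.e. by Theorem B. Moreover $\mu\ll\mathcal H^{n-1}$ and $|u^*|\le Mu$, so (1.1) gives part 1.

By part 1, the functional $Eu\mapsto-\int u\cdot df$, defined for $u\in C_c^\infty$, is bounded in the $L^1$ norm. A Hahn–Banach extension to $L^1(\mathbb R^n;\mathbb M)$ is represented by the required $\sigma$. ∎

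## 5. Proof of Theorem C

Fix $\zeta\in C^\infty(\mathbb R;[0,1])$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. In this section $\varepsilon\in(0,1)$ and $L\ge1$ are free parameters. Put
$$\lambda(v)=\zeta\big(\varepsilon\log(|v|/L)\big),\qquad F^{ij}(v)=\tfrac12\lambda(v)\,v_iv_j ,$$
with $\lambda(0)=1$. These functions are smooth and compactly supported. We have $\lambda=1$ on $B_L$ and $|v||\nabla\lambda|+|v|^2|D^2\lambda|\le C\varepsilon$. Hence, for $\xi\in\mathbb M$,
$$
|D^2F^{ij}(v):\xi-\lambda(v)\xi_{ij}|\le C\varepsilon|\xi|,\qquad|\nabla F^{ij}(v)|\le C|v|,\tag{5.1}
$$
with $C$ independent of $\varepsilon$ and $L$. Define the *truncated strain* to be the $\mathbb M$-valued distribution
$$(E_{\varepsilon,L}u)_{ij}=\operatorname{div}\big(\nabla F^{ij}(u)\big).$$

**Lemma 5.1.** *Let $u\in BD(\Omega)$. Then $E_{\varepsilon,L}u$ is a finite measure. There is a Borel function $\theta:\Omega\to[0,1]$, equal to $\lambda(u)$ Lebesgue-a.e., such that*
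$$|E_{\varepsilon,L}u-\theta Eu|\le C\varepsilon|Eu|\quad\text{as measures}.\tag{5.2}$$
*If $\sigma\in W^{1,1}(\Omega;\mathbb M)$ is bounded and has compact support in $\Omega$, then*
$$\int\tilde\sigma:dE_{\varepsilon,L}u=-\sum_{i,j}\int\nabla\sigma_{ij}\cdot\nabla F^{ij}(u)\,dx,\tag{5.3}$$
$$\lim_{L\to\infty}\int\tilde\sigma:dE_{\varepsilon,L}u=\int\tilde\sigma:dEu.\tag{5.4}$$

*Proof.* Extend $u$ by zero, and set $u_r=u*\rho_r$ and $\theta_r=\lambda(u_r)*\rho_r$. Along a sequence $r\to0$, the functions $\theta_r$ converge weakly\* in $L^\infty(\Omega,|Eu|+\mathcal L^n)$ to some $\theta$ with values in $[0,1]$. They also converge to $\lambda(u)$ in $L^1(\Omega)$, so $\theta=\lambda(u)$ Lebesgue-a.e.

Let $\varphi\in C_c^\infty(\Omega;\mathbb M)$. For small $r$, (1.2) and (5.1) give
$$
\Big|\langle E_{\varepsilon,L}u_r,\varphi\rangle-\int\big((\lambda(u_r)\varphi)*\rho_r\big):dEu\Big|\le C\varepsilon\int|\varphi|*\rho_r\,d|Eu| .
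$$
Here $(\lambda(u_r)\varphi)*\rho_r-\theta_r\varphi\to0$ uniformly, and $E_{\varepsilon,L}u_r\to E_{\varepsilon,L}u$ in distributions. Passing to the limit proves (5.2). In particular, $|E_{\varepsilon,L}u|\le C|Eu|$.

Formula (5.3) holds for $\sigma*\rho_r$ by definition. These functions converge to $\sigma$ in $W^{1,1}$. By (F1) and (F2), they also converge boundedly to $\tilde\sigma$ at $|Eu|$-a.e. point. Since $\nabla F^{ij}$ is bounded, (5.3) follows.

Finally, (5.1) and dominated convergence give $E_{\varepsilon,L}u\to Eu$ in distributions as $L\to\infty$. The densities of these measures with respect to $|Eu|$ are uniformly bounded. They therefore converge weakly\* in $L^\infty(|Eu|)$, which proves (5.4). ∎

**Proof of Theorem C.** Write $p_k=Eu_k-e_k$ and $p=Eu-e$. Passing to a subsequence, assume that the lower limit is a limit, and that $u_k\to u$ and $\alpha_k\to\alpha$ a.e. We use the following consequence of the Dunford–Pettis and Egorov theorems:
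$$
g_k\rightharpoonup g\text{ in }L^1,\quad b_k\to b\text{ a.e.},\quad\sup_k\|b_k\|_\infty<\infty\quad\Longrightarrow\quad b_kg_k\rightharpoonup bg\text{ in }L^1.\tag{5.5}
$$

Let $\theta_k^{\varepsilon,L}$ be the function given by Lemma 5.1 for $u_k$. Define $\mathbb M$-valued measures on $\Omega\times\mathbb R^m$ by
$$
\Pi_k^{\varepsilon,L}=(\mathrm{id},\tilde\alpha_k)_\#\big(\theta_k^{\varepsilon,L}p_k\big),\qquad\Pi=(\mathrm{id},\tilde\alpha)_\#\,p .
$$
Their total variations are bounded uniformly in $k$, $\varepsilon$ and $L$.

Let $\Sigma\in C_c^\infty(\Omega\times\mathbb R^m;\mathbb M)$ with $|\Sigma|\le1$. Put $\sigma_k(x)=\Sigma(x,\alpha_k(x))$ and $\sigma(x)=\Sigma(x,\alpha(x))$. By the chain rule and (5.5), $\nabla\sigma_k\rightharpoonup\nabla\sigma$ in $L^1$. Also $\tilde\sigma_k=\Sigma(\cdot,\tilde\alpha_k)$ outside $S_{\alpha_k}$. By (5.2),
$$
\int\Sigma:d\Pi_k^{\varepsilon,L}=\int\tilde\sigma_k:dE_{\varepsilon,L}u_k-\int\lambda(u_k)\,\sigma_k:e_k\,dx+r_k,\qquad|r_k|\le C_0\varepsilon,
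$$
where $C_0=C\sup_k|Eu_k|(\Omega)$.

By (5.3) and (5.5), as $k\to\infty$ the first two terms on the right converge to
$$\int\tilde\sigma:dE_{\varepsilon,L}u-\int\lambda(u)\,\sigma:e\,dx .$$
By (5.4), this tends to $\int\tilde\sigma:dp=\int\Sigma:d\Pi$ as $L\to\infty$. Therefore
$$\limsup_{L\to\infty}\ \limsup_{k\to\infty}\Big|\int\Sigma:d\big(\Pi_k^{\varepsilon,L}-\Pi\big)\Big|\le C_0\varepsilon.\tag{5.6}$$

Choose a sequence $(\Sigma_i)$ of such test functions that is dense in the unit ball of $C_0(\Omega\times\mathbb R^m;\mathbb M)$. For each $j$, take $\varepsilon_j=2^{-j}$. By (5.6) we can choose $L_j$, and then $k_j>k_{j-1}$, so that $\Pi_j:=\Pi_{k_j}^{\varepsilon_j,L_j}$ satisfies
$$\Big|\int\Sigma_i:d(\Pi_j-\Pi)\Big|\le(C_0+1)\varepsilon_j\quad\text{for all }i\le j.$$
Then $\Pi_j\overset*\rightharpoonup\Pi$.

Apply Reshetnyak's lower semicontinuity theorem [AFP, Theorem 2.38] to $\Phi$ on the open set $\Omega\times\mathbb R^m$. The graph maps are injective, so pushing forward by them preserves total variations and polar densities. We obtain
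$$
\mathcal D(\alpha,p)\le\liminf_j\int\theta_{k_j}^{\varepsilon_j,L_j}\,\Phi\Big(x,\tilde\alpha_{k_j},\frac{dp_{k_j}}{d|p_{k_j}|}\Big)d|p_{k_j}|\le\lim_k\mathcal D(\alpha_k,p_k),
$$
because $0\le\theta_{k_j}^{\varepsilon_j,L_j}\le1$ and $\Phi\ge0$. ∎

## 6. Quasistatic evolutions: proof of Theorem D

### 6.1 The model

This is the model of [CO1, §5], with an arbitrary exponent and a general dissipation density. Let $\mathbb M_D\subset\mathbb M$ be the trace-free matrices. The data are:

- a bounded connected Lipschitz open set $\Omega$, with outer normal $\nu$, and a nonempty relatively open set $\Gamma\subset\partial\Omega$;
- an exponent $q\in(1,\infty)$ and a boundary datum $w\in AC([0,T];H^1(\mathbb R^n;\mathbb R^n))$;
- a continuous function $d:[0,1]\to[0,\infty)$;
- symmetric positive definite operators $\mathbf C(a)$ on $\mathbb M$, continuous and nondecreasing in $a\in[0,1]$;
- a continuous function $\Phi:[0,1]\times\mathbb M_D\to[0,\infty)$, nondecreasing in $a$, convex and positively $1$-homogeneous in $\xi$, with $\Phi(a,\xi)\ge c_0|\xi|$ for some $c_0>0$.

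Damage variables belong to $W^{1,q}(\Omega;[0,1])$. For $v\in H^1(\mathbb R^n;\mathbb R^n)$, let $\mathcal A(v)$ be the set of triples
$$(u,e,p)\in BD(\Omega)\times L^2(\Omega;\mathbb M)\times\mathcal M_b(\Omega\cup\Gamma;\mathbb M_D)$$
such that $Eu=e+p$ in $\Omega$ and $p=(v-u)\odot\nu\,\mathcal H^{n-1}$ on $\Gamma$. Here $\odot$ is the symmetrized tensor product. Define
$$
\mathcal E(\alpha,e)=\int_\Omega\Big(\tfrac12\mathbf C(\alpha)e:e+d(\alpha)+|\nabla\alpha|^q\Big)dx,\qquad\mathcal D(\alpha,p)=\int_{\Omega\cup\Gamma}\Phi\Big(\tilde\alpha,\frac{dp}{d|p|}\Big)d|p| .
$$
On $\Gamma$, $\tilde\alpha$ denotes the trace. It agrees $\mathcal H^{n-1}$-a.e. with the Lebesgue value of any Sobolev extension of $\alpha$. The functional $\mathcal D$ is nondecreasing in $\alpha$ and subadditive in $p$.

A state $(\alpha,u,e,p)$ with $(u,e,p)\in\mathcal A(v)$ is *stable* for $v$ if
$$\mathcal E(\alpha,e)\le\mathcal E(\hat\alpha,\hat e)+\mathcal D(\hat\alpha,\hat p-p)$$
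for all damage variables $\hat\alpha\le\alpha$ and all $(\hat u,\hat e,\hat p)\in\mathcal A(v)$.

An *energetic solution* is a map $t\mapsto(\alpha(t),u(t),e(t),p(t))$ on $[0,T]$ such that $\alpha$ is nonincreasing in time, the state at each time $t$ is stable for $w(t)$, and
$$
\mathcal E(\alpha(t),e(t))+\mathcal V(t)=\mathcal E(\alpha(0),e(0))+\int_0^t\langle\sigma(s),E\dot w(s)\rangle\,ds\tag{6.1}
$$
for every $t$. Here $\sigma=\mathbf C(\alpha)e$, the bracket is the $L^2(\Omega)$ product, and
$$\mathcal V(t)=\sup_{0=s_0<\dots<s_N=t}\ \sum_{j=1}^N\mathcal D\big(\alpha(s_j),p(s_j)-p(s_{j-1})\big).$$
Theorem D asserts that every state that is stable for $w(0)$ is the initial value of an energetic solution.

### 6.2 Proof

We follow the time-discretization scheme of [DDM, Cr]. The new input is Theorem C, used in Step 1. Convergence of triples means convergence of $u$ in $L^1$, of $e$ weakly in $L^2$, and of $p$ weakly\* in $\mathcal M_b(\Omega\cup\Gamma)$.

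*Step 1: compactness and lower semicontinuity.* The Poincaré inequality $\|u\|_{L^1(\Omega)}\le C(|Eu|(\Omega)+\|u\|_{L^1(\Gamma)})$ in $BD$ [Te, DDM] gives
$$\|u\|_{BD}\le C\big(\|e\|_2+|p|(\Omega\cup\Gamma)+\|v\|_{H^1}\big)\quad\text{on }\mathcal A(v).\tag{6.2}$$
Suppose that $v_k\to v$ in $H^1$ and $(u_k,e_k,p_k)\in\mathcal A(v_k)$, with $e_k$ and $p_k$ bounded. By (6.2), a subsequence converges to a triple $(u,e,p)$. We claim that $(u,e,p)\in\mathcal A(v)$ and that, along this subsequence,
$$\mathcal D(\alpha,p)\le\liminf_k\mathcal D(\alpha_k,p_k)\quad\text{whenever }\alpha_k\rightharpoonup\alpha\text{ in }W^{1,q}.\tag{6.3}$$

Take an open ball $B\supset\overline\Omega$, and consider the open set $\Omega^*=B\setminus(\partial\Omega\setminus\Gamma)$. Extend the triples by $(v_k,Ev_k,0)$ outside $\overline\Omega$. By the trace theorem in $BD$, the two conditions defining $\mathcal A(v_k)$ are equivalent to $Eu_k=e_k+p_k$ in $\Omega^*$. This identity passes to the limit.

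Extend the $\alpha_k$ by a bounded linear extension operator. Extend $\Phi$ to $\mathbb R\times\mathbb M$ by truncating $a$ to $[0,1]$ and setting $\Phi=\infty$ off $\mathbb M_D$. Theorem C on $\Omega^*$ then gives (6.3).

*Step 2: stability passes to the limit.* In the setting of Step 1, suppose that $(\alpha_k,u_k,e_k,p_k)$ is stable for $v_k$. We may assume that $\alpha_k\to\alpha$ a.e. Given a competitor $(\hat\alpha,\hat u,\hat e,\hat p)$ for the limit state, put
$$\hat\alpha_k=\hat\alpha\wedge\alpha_k,\qquad(z,g,\pi)=(\hat u-u,\hat e-e,\hat p-p)\in\mathcal A(0).$$
Test stability with $(\hat\alpha_k,u_k+z,e_k+g,p_k+\pi)$. Since $\hat\alpha_k\le\hat\alpha$,
$$0\le\mathcal E(\hat\alpha_k,e_k+g)-\mathcal E(\alpha_k,e_k)+\mathcal D(\hat\alpha,\pi).$$
The difference of the energies equals
$$
\begin{aligned}
&\tfrac12\langle\mathbf C(\hat\alpha_k)g,g+2e_k\rangle+\int_\Omega\big(d(\hat\alpha_k)-d(\alpha_k)+|\nabla\hat\alpha|^q\big)dx\\
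&\qquad-\tfrac12\big\|(\mathbf C(\alpha_k)-\mathbf C(\hat\alpha_k))^{1/2}e_k\big\|_2^2-\|\nabla(\hat\alpha\vee\alpha_k)\|_q^q .
\end{aligned}
$$
The first line converges, since $\hat\alpha_k\to\hat\alpha$ a.e. In the second line, the functions inside the norms converge weakly to $(\mathbf C(\alpha)-\mathbf C(\hat\alpha))^{1/2}e$ and $\nabla\alpha$. The upper limit of the difference is therefore at most $\mathcal E(\hat\alpha,\hat e)-\mathcal E(\alpha,e)$. So the limit state is stable for $v$.

*Step 3: discrete evolutions.* Let $t_i=iT/k$, and start from the given initial state. For $i\ge1$, let $(\alpha^i,u^i,e^i,p^i)$ minimize
$$\mathcal E(\alpha,e)+\mathcal D(\alpha,p-p^{i-1})$$
among damage variables $\alpha\le\alpha^{i-1}$ and triples in $\mathcal A(w(t_i))$. A minimizer exists by Step 1. It is stable, because for $\hat\alpha\le\alpha^i$,
$$\mathcal D(\hat\alpha,\hat p-p^{i-1})\le\mathcal D(\hat\alpha,\hat p-p^i)+\mathcal D(\alpha^i,p^i-p^{i-1}).$$

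Use the subscript $k$ for the interpolants that take the $i$-th value on $[t_i,t_{i+1})$. Compare the $i$-th minimizer with $(\alpha^{i-1},u^{i-1}+\Delta,e^{i-1}+E\Delta,p^{i-1})$, where $\Delta=w(t_i)-w(t_{i-1})$, and sum. This gives
$$
\mathcal E(\alpha^i,e^i)+\sum_{l=1}^i\mathcal D(\alpha^l,p^l-p^{l-1})\le\mathcal E(\alpha^0,e^0)+\int_0^{t_i}\langle\sigma_k,E\dot w\rangle\,ds+\delta_k,\tag{6.4}
$$
where $\delta_k=C\sum_l\big(\int_{t_{l-1}}^{t_l}\|E\dot w\|_2\,ds\big)^2\to0$.

The right side grows at most linearly in $\max_i\|e^i\|_2$, while $\mathcal E$ grows quadratically. Hence $\|e_k(t)\|_2$, $\|\alpha_k(t)\|_{W^{1,q}}$ and the variation in time of $p_k$ are uniformly bounded. By monotonicity, the variation in time of $\alpha_k$ in $L^1$ is at most $|\Omega|$.

*Step 4: the limit.* We apply Helly's theorem for maps with values in the dual of a separable space [DDM, Lemma 7.2]. Along a subsequence, for every $t$,
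$$\alpha_k(t)\rightharpoonup\alpha(t)\ \text{ in }W^{1,q},\qquad p_k(t)\overset*\rightharpoonup p(t).$$
The map $\alpha$ is nonincreasing.

By Steps 1 and 2, every limit point of $(u_k(t),e_k(t))$ yields a stable state. In particular, it minimizes $\mathcal E(\alpha(t),e)$ over the convex set of pairs $(u,e)$ with $(u,e,p(t))\in\mathcal A(w(t))$. Strict convexity determines $e$, and (6.2) then determines $u$. So $(u_k(t),e_k(t))$ converges for every $t$ without further extraction, and the limit state is stable.

Moreover, $\sigma_k(t)\rightharpoonup\sigma(t)$ in $L^2$. The map $\sigma:[0,T]\to L^2$ is bounded, and it is strongly measurable by Pettis' theorem.

*Step 5: energy balance.* Let $0=s_0<\dots<s_N=t$. Monotonicity and subadditivity give
$$\sum_j\mathcal D\big(\alpha_k(s_j),p_k(s_j)-p_k(s_{j-1})\big)\le\sum_{0<t_l\le t}\mathcal D(\alpha^l,p^l-p^{l-1}).$$
The differences of the triples at times $s_j$ and $s_{j-1}$ belong to $\mathcal A(w_k(s_j)-w_k(s_{j-1}))$. So (6.3) applies to each term on the left. Passing to the limit in (6.4), and then taking the supremum over partitions, proves "$\le$" in (6.1).

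For the reverse inequality, put $\Delta_j=w(s_j)-w(s_{j-1})$. Test stability at time $s_{j-1}$ with
$$\big(\alpha(s_j),\,u(s_j)-\Delta_j,\,e(s_j)-E\Delta_j,\,p(s_j)\big)$$
and sum over $j$. Writing $s^+=s_j$ for $s\in(s_{j-1},s_j]$, we get
$$
\mathcal E(\alpha(t),e(t))+\mathcal V(t)\ge\mathcal E(\alpha(0),e(0))+\int_0^t\langle\sigma(s^+),E\dot w(s)\rangle\,ds-C\sum_j\|E\Delta_j\|_2^2 .\tag{6.5}
$$
The last sum tends to zero with the mesh of the partition.

Consider the partitions with interior points $(\tau+r\mathbb Z)\cap(0,t)$, where $0<\tau<r$. The average over $\tau$ of $\int_0^t\|\sigma(s^+)-\sigma(s)\|_2\,ds$ equals
$$\frac1r\int_0^r\!\!\int_0^t\|\sigma((s+\tau)\wedge t)-\sigma(s)\|_2\,ds\,d\tau .$$
This tends to zero as $r\to0$, by continuity of translations in $L^1$. We can therefore choose partitions with vanishing mesh along which $\sigma(s^+)\to\sigma(s)$ in measure. Since $\sigma$ is bounded, dominated convergence in (6.5) proves "$\ge$" in (6.1). ∎

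## References

[ACD] L. Ambrosio, A. Coscia, G. Dal Maso, Fine properties of functions with bounded deformation, *Arch. Rational Mech. Anal.* 139 (1997), 201–238.

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press, 2000.

[Ba] J.-F. Babadjian, Traces of functions of bounded deformation, arXiv:1308.5497.

[CFI] S. Conti, M. Focardi, F. Iurlano, Which special functions of bounded deformation have bounded variation?, arXiv:1502.07464.

[Cr] V. Crismale, Globally stable quasistatic evolution for a coupled elastoplastic-damage model, *ESAIM Control Optim. Calc. Var.* 22 (2016), 883–912.

[CO1] V. Crismale, G. Orlando, A Reshetnyak-type lower semicontinuity result for linearised elasto-plasticity coupled with damage in $W^{1,n}$, arXiv:1707.03801.

[CO2] V. Crismale, G. Orlando, A lower semicontinuity result for linearised elasto-plasticity coupled with damage in $W^{1,\gamma}$, $\gamma>1$, arXiv:1909.09615.

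[DDM] G. Dal Maso, A. DeSimone, M. G. Mora, Quasistatic evolution problems for linearly elastic–perfectly plastic materials, *Arch. Ration. Mech. Anal.* 180 (2006), 237–291.

[DR] G. De Philippis, F. Rindler, Fine properties of functions of bounded deformation – an approach via linear PDEs, arXiv:1911.01356.

[FPS] M. Friedrich, M. Perugini, F. Solombrino, Lower semicontinuity for functionals defined on piecewise rigid functions and on $GSBD$, arXiv:2002.08133.

[GLPS] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, *J. Funct. Anal.* 76 (1988), 110–125.

[GRV] F. Gmeineder, B. Raiţă, J. Van Schaftingen, On limiting trace inequalities for vectorial differential operators, arXiv:1903.08633.

[Le] A. K. Lerner, A pointwise estimate for the local sharp maximal function with applications to singular integrals, *Bull. Lond. Math. Soc.* 42 (2010), 843–856.

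[Ma] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[MZ] N. G. Meyers, W. P. Ziemer, Integral inequalities of Poincaré and Wirtinger type for BV functions, *Amer. J. Math.* 99 (1977), 1345–1360.

[PS] B. Perthame, P. E. Souganidis, A limiting case for velocity averaging, *Ann. Sci. École Norm. Sup.* 31 (1998), 591–598.

[SV] D. Spector, J. Van Schaftingen, Optimal embeddings into Lorentz spaces for some vector differential operators via Gagliardo's lemma, *Rend. Lincei Mat. Appl.* 30 (2019), 413–436.

[Te] R. Temam, *Problèmes mathématiques en plasticité*, Gauthier-Villars, 1983.
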